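# A Malmquist theorem in order two, and Bank's growth conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, up to birational equivalence, the second-order algebraic differential equations F(t,y,y′,y″)=0 that have one meromorphic solution satisfying no first-order algebraic equation. We deduce Bank's conjecture that every meromorphic solution of a second-order algebraic equation satisfies T(r,y)=O(exp rᶜ). We also prove that a non-autonomous polynomial system in the plane is complete as soon as it has one Zariski dense entire solution.

## 1. Introduction

Bustinduy and Giraldo [BG], building on Brunella [Br1], proved that a polynomial vector field on ℂ² with one non-algebraic entire trajectory is complete. Behind this lies Malmquist's question: how much of an algebraic differential equation is determined by a single global solution?

**Known results.** In order one, a transcendental meromorphic solution forces the equation to be of Riccati or Weierstrass type [Ma, Er]. All meromorphic solutions have finite order [Go].

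In order two, the most general result I know is Guillot's [Gu]. It treats meromorphic vector fields on surfaces, that is, *autonomous* equations. The Painlevé–Gambier classification allows dependence on t, but it assumes that y″ is rational in y,y′ and imposes a condition on *all* solutions.

In 1975 Bank [Ba] conjectured that meromorphic solutions of second-order equations satisfy T(r,y)=O(exp rᶜ). This is the case n=2 of Hayman's "classical conjecture" [Ha]. It was known for homogeneous equations [St1], for entire solutions under a non-degeneracy condition [Ha], and for particular families [HW, CNW]. See [CNW] for a survey. The recent papers [ENZ, Mq] settle the autonomous equations F(y⁽ⁿ⁾,y)=0.

**New results.** Let k be the algebraic closure of ℂ(t). Let 𝓜 be the union of the fields of meromorphic functions on the finite algebraic branched covers of the t-plane. It is a differential field for D=d/dt. It contains k and all meromorphic functions on ℂ, and its field of constants is ℂ.

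Call an extension F⊂F₁ of differential fields, of transcendence degree one,

- *Riccati* if F₁=F(x) with x′=ax²+bx+c and a,b,c∈F;
- *Weierstrass* if F₁ is the function field of a genus one curve over F and F̄F₁=F̄(X,Y), with Y²=4X³−c₂X−c₃, X′=hY, cᵢ∈ℂ and h∈F̄.

**Theorem A.** *Let k⊂𝒦⊂𝓜 be a differential field, finitely generated and of transcendence degree 2 over k. Then one of the following holds.*

- **(T)** *There is a tower k⊂𝓛⊂𝒦 in which each step is Riccati or Weierstrass.*
- **(L)** *𝒦=k(u₁/u₀,u₂/u₀), where (u₀,u₁,u₂) solves a linear differential system over k.*
- **(A)** *𝒦 is generated over k by the abelian functions of a complex abelian surface, evaluated at (u₁,u₂) with uᵢ′∈k.*
- **(E)** *𝒦=k(℘(u), ℘ᵤ(u), ζ(u)−v), where the Weierstrass functions have invariants g₂,g₃∈k, and (u,v)′=M(u,v)+ξ with ξ∈k². Here M is the matrix of the Picard–Fuchs system satisfied by the pairs (period, quasi-period).*
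- **(P)** *𝒦=k(w(τ),w′(τ)), where τ∈k∖ℂ and w solves one of the Painlevé equations I–V.*

The auxiliary functions uᵢ,u,v,w may be multivalued. If y is meromorphic in ℂ and satisfies an algebraic equation of order two but none of order one, the theorem applies to 𝒦=k(y,y′,y″). There is no restriction on the form or degree of the equation.

**Theorem B (Bank's conjecture).** *Let y be meromorphic in ℂ and satisfy F(t,y,y′,y″)=0, with F a nonzero polynomial. Then T(r,y)=O(exp rᶜ) for some c.*

**Theorem C.** *Let F,G∈ℂ[t,x,y]. Suppose that the system x′=F(t,x,y), y′=G(t,x,y) has one entire solution with x,y algebraically independent over ℂ(t). Then all its solutions are entire.*

The functions exp(exp tⁿ) show that the form of the bound in Theorem B is optimal. The solution (eᵗ,0) of x′=x, y′=y² shows that Theorem C needs the independence hypothesis. To my knowledge all three theorems are new.

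**Method.** We regard 𝒦 as the function field of a surface over k. The solution defines a nef class, and on a suitable model this class is orthogonal to the poles of D. Surface theory then gives the list.

The nef class and the use of repeated blow-ups in §3 follow McQuillan [Mc]. Lemma 1 is a non-autonomous form of Seidenberg's reduction of singularities, and Lemma 3 adapts the index formulas of [Br2]. The link between anticanonical pairs and Painlevé equations is due to Okamoto, Sakai and Saito–Takebe–Terajima.

## 2. The polar divisor

A *model* is a normal projective surface X over k with function field 𝒦. Its *polar divisor* P is the smallest effective divisor with D(𝒪_X)⊂𝒪_X(P). We also write P for its support. We say that D is *regular* on X if P=0.

A model spreads out to a family of complex surfaces over a finite cover of the t-line. There D is a rational vector field with Dt=1. We use its holomorphic flow off P, always discarding finitely many values of t.

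Let q∈P be a smooth point of X with maximal ideal 𝔪=(x,y). Let f be a local equation of P, and put

θ = fD = f∂ₜ+(θx)∂ₓ+(θy)∂ᵧ.

Off P we put θ=D. An irreducible curve {h=0} is *invariant* if θh∈(h). The functions f,θx,θy have no common factor. Hence θ induces a nonzero k-linear derivation on each invariant component of P.

We call q *singular* if θ𝔪⊂𝔪. There are finitely many singular points. At each of them θ has a k-linear *linear part* on 𝔪/𝔪². A singular point is *simple* if P has normal crossings and invariant branches there, and the linear part is not nilpotent.

**Lemma 1.** *There is a smooth model on which P has simple normal crossings and every singular point is simple.*

*Proof.* Start with a smooth model on which P lies in a simple normal crossing divisor Δ. Repeatedly blow up all non-simple singular points, replacing Δ by its total transform. If this never stops, König's lemma gives an infinite chain q₀,q₁,… of infinitely near non-simple singular points. Call qᵢ a *corner* if it is a node of Δ, and *free* otherwise.

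*Case 1: the points are eventually all corners, or eventually all free.* In the second situation they follow a smooth formal curve transverse to Δ. So in both situations, after dropping initial terms, there are formal coordinates x,y at q₀ in which all the blow-ups are monomial. Let xᵢ,yᵢ be the monomial coordinates at qᵢ. Then

(1, Dxᵢ/xᵢ, Dyᵢ/yᵢ) = (1, Dx/x, Dy/y)

as fractional ideals.

Along an infinite sequence of monomial blow-ups, every nonzero series becomes a monomial times a unit, and any two monomials become comparable for divisibility. So for large i this ideal is (1/g), with g a monomial. We have f | g, so g is not a unit. After exchanging the coordinates, gDxᵢ/xᵢ is therefore a unit.

Since fDxᵢ is regular, g/f divides xᵢ. If g/f is not a unit, then θxᵢ is a unit and qᵢ is not singular. If g/f is a unit, both axes are invariant and qᵢ is simple. Either is a contradiction.

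*Case 2: there are infinitely many points of both kinds.* Termwise differentiation shows the following. For a valuation ν that is monomial in local coordinates x,y, the minimum of ν(Dg/g) over g∈𝒦* is attained at g=t, x or y.

At a free point q of the chain write Δ={x=0}. Take the lexicographic valuation ν(xⁱyʲ)=(i,j), which depends only on Δ and q. Write the minimum as (−ρ,n(q)), where ρ≥1. The series A₁=x^ρDx/x and A₂=x^ρDy are regular, and

n(q)=min(ord A₁(0,y), ord A₂(0,y)−1).

We claim that n(q)≥1. If Δ is not invariant, then f=x^{ρ−1}, θx=A₁ and A₂(0,y)=0, so n(q)≤0 would make q nonsingular. If Δ is invariant, then f=x^ρ. Here A₂(q)=0 because q is singular, and the eigenvalues A₁(q) and ∂ᵧA₂(q) vanish because q is not simple. This proves the claim.

Let q′ be the next free point and put n=n(q). For a general choice of y, the component of Δ through q′ is given by a monomial valuation w with coprime weights w(x)=a, w(y)=b. The point q′ is u=c on it, where u=yᵃ/xᵇ and c∈k*. If a corner lies between q and q′, then a≥2.

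Let μ be the least weight of the three series x^ρ, A₁, A₂/y. Then μ≤bn. The terms of weight μ therefore have y-exponents at most n, and these exponents are congruent modulo a.

- If x^ρ or A₁ has weight μ, its initial form is a monomial times a polynomial in u of degree at most n/a. Taking g=t or g=x gives n(q′)≤n/a.
- Otherwise D(u−c) has the same initial form as a·uDy/y. This form vanishes at u=c to order at most (n+1)/a. Taking g=u−c gives n(q′)≤(n+1)/a−1≤n/a.

So the positive integers n(q) never increase, and they are at least halved infinitely often. This is impossible. ∎

## 3. The class of the solution

Choose an *end*, that is, a place of k over t=∞. Every element of 𝓜 becomes a meromorphic function of some t^{1/N} for large |t|. We use Nevanlinna theory on this region, dividing by N. Its basic theorems hold with an additional error O(log r). An element of 𝓜∖k has an essential singularity at some end. We choose an end where this happens for an element of 𝒦.

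The inclusion 𝒦⊂𝓜 defines a Zariski dense holomorphic section γ of the family obtained from any model X. This gives characteristic functions T(r,Λ) for Cartier divisors Λ. It also gives proximity and counting functions m(r,W), N(r,W) for proper closed subschemes W.

Vertical divisors of the family contribute O(log r), and any inclusion of fractional ideals on X extends to the family after a vertical twist. So these functions are defined up to O(log r), and such inclusions give the usual inequalities with that error.

Fix the characteristic T(r) of an ample divisor on one model. Then T(r)/log r→∞, and T(r,g)=O(T(r)) for g∈𝒦. By Borel's lemma choose rₙ→∞ with T(rₙ+1/T(rₙ))≤2T(rₙ). The lemma on the logarithmic derivative gives

m(rₙ,Dg/g)=o(T(rₙ)) for every g∈𝒦*. (1)

Along a fixed nonprincipal ultrafilter, define on every ℚ-factorial model

α·Λ = lim T(rₙ,Λ)/T(rₙ).

This is linear and compatible with pull-back. It is positive on ample divisors and, by the first main theorem, nonnegative on effective ones. It vanishes on a numerically trivial Λ, because H+mΛ is ample for all m∈ℤ when H is ample. Thus α is a nonzero nef class on every such model.

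If π blows up a smooth point q, with exceptional curve E, put

m_q = α·E = lim (m(rₙ,q)+N(rₙ,q))/T(rₙ).

The class on the blow-up is π*α−m_qE. So the blow-up lowers α² by m_q², while α² remains nonnegative.

**Proposition 2.** *There is a smooth model on which P has simple normal crossings and α·P=0.*

*Proof.* Take a model as in Lemma 1. Let Q be the set of singular points at which the support of P is smooth, and let p_q be the multiplicity of P at q∈Q. We first show that

α·P ≤ Σ_{q∈Q} p_q m_q. (2)

At each point q∈P one of the following holds.

1. The point is nonsingular. Then θg is a unit for some unit g, so 1/f∈𝒪·Dg/g.
2. For a branch {x=0} of P, the function θx/x is a unit. Then 1/f∈𝒪·Dx/x. This covers all singular nodes of P.
3. We have q∈Q and f=x^{p_q}, and only the eigenvalue along P is nonzero. Then 𝔪=(x,θy), so 𝔪^{p_q}/f⊂𝒪+𝒪·Dy.

By quasi-compactness there are finitely many gⱼ∈𝒦* with

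(∏_{q∈Q} 𝔪_q^{p_q})·𝒪(P) ⊂ 𝒪+Σⱼ 𝒪·Dgⱼ/gⱼ.

By (1), m(rₙ,P) ≤ Σ p_q m(rₙ,q)+o(T(rₙ)).

Now suppose that γ meets P at a large time t₀. Derivatives of holomorphic functions are holomorphic, so θx=fDx and θy=fDy vanish at γ(t₀). Thus γ(t₀) lies on the section defined by a singular point q.

In case 2, the pole of Dx/x at t₀ is simple, so f∘γ has a simple zero. Hence q is not a node, and q∈Q. In case 3 the inclusion gives ord_{t₀}f ≤ p_q·ord_{t₀}𝔪. Therefore N(r,P) ≤ Σ p_q N(r,q)+O(log r), which proves (2).

Next blow up q∈Q. Let λ₁,λ₂ be the eigenvalues normal and tangent to P.

- If the linear part is scalar, θ vanishes once along E. After division it is everywhere transverse to E, so there is no singular point over q.
- Otherwise the new polar divisor is π*P, and E is invariant. The singular points on E are the node, with eigenvalues λ₁−λ₂ and λ₂, and, if λ₁≠λ₂, one other point, with eigenvalues λ₁ and λ₂−λ₁. They are simple, and P has multiplicity p_q at the second.

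Blow up all points of Q and repeat. The cardinality of Q never increases, so the scalar case eventually stops occurring. From then on α·P and the multiplicities p_q stay constant. Since α² remains nonnegative, Σ_{q∈Q}m_q² tends to zero. Now (2) gives α·P=0. ∎

**Order one.** The same estimates apply to a finitely generated differential field k⊂𝓛⊂𝓜 of transcendence degree one, at a suitable end. Only case 1 occurs, so deg P=0. Thus *D is regular on the smooth projective curve of 𝓛*. This is Malmquist's theorem.

## 4. A model on which P is nef

Let B be the reduced sum of the invariant components of P. We use dlt surface pairs (X,B), as in [KM]. Such an X is locally the quotient of a smooth chart by a finite group acting freely outside the origin, and B lifts to a normal crossing divisor. The derivation D lifts to these charts, and its polar divisor there is the pull-back of P.

**Lemma 3.** *Let (X,B) be dlt and let C be an irreducible curve.*

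*(a) If C is not invariant, then (P+C)·C≥0. If equality holds, θ is everywhere transverse to C in the charts.*

*(b) If C⊂B, then (K_X+B)·C≤P·C.*

*Proof.* (a) Let h be a reduced equation of C in a chart. The functions θh restricted to C define a nonzero section of the orbifold line bundle 𝒪(P+C)|_C. It vanishes exactly where transversality fails.

(b) The restriction of θ to C is a nonzero vector field that vanishes where C meets other branches of B. It defines a nonzero section of 𝒪(P−K_X−B)|_C.

In both cases take degrees. ∎

**Proposition 4.** *There is a model X with (X,B) dlt, P nef and α·P=0. On it P²=0, and P·C=0 for every component C of P.*

*Proof.* Start from Proposition 2. If P·C<0, then C⊂P and C²<0. By Lemma 3, C is invariant and (K_X+B)·C<0. So C can be contracted, and the new pair is projective and dlt [KM, §3.3]. The equality α·P=0 persists, since α is orthogonal to every component of P.

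After finitely many steps P is nef. The Hodge index theorem then shows that P is numerically a multiple of α, possibly zero. The last assertions follow. ∎

We note that D lifts regularly to the minimal resolution of a singular point of X outside P. Indeed, its flow makes the family locally a product there.

## 5. Proof of Theorem A

### 5.1 Fibrations and regular models

**Lemma 5.** *If some model has a fibration over a curve with P contained in fibres, then (T) holds. If D is regular on some model, then (T), (L) or (A) holds.*

*Proof.* Take the fibration with connected fibres, and let 𝓛 be the function field of its base. For g∈𝓛, the function Dg is regular on the complete generic fibre, so Dg∈𝓛. Thus D is regular on the generic fibre, and by §3 it is regular on the base.

The theorem of Fuchs and Poincaré [Mt] describes regular derivations on smooth projective curves. They give a Riccati extension in genus 0 and a Weierstrass extension in genus 1. In higher genus they give transcendental constants after an algebraic extension, which is impossible here. In genus 0 the required rational point exists by Tsen's theorem. This proves (T).

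Now let D be regular on X. Its flow identifies nearby fibres of the family, so X≅X₀×_ℂ k for a complex projective surface X₀. Then D=∂ₜ+ξ with ξ∈Lie(Aut⁰X₀)⊗k. Minimal resolution and contraction of (−1)-curves are Aut⁰-equivariant, so we may take X₀ smooth and minimal.

Since 𝒦 has no new constants, Rosenlicht's theorem shows that Aut⁰X₀ has a dense orbit. Hence X₀ is a ℙ¹-bundle, ℙ² or an abelian surface. These give (T), (L) and (A) respectively. ∎

We say that a divisor *moves* if some multiple has two independent sections. A nef divisor Z≠0 with Z²=0 that moves defines a fibration. Every curve orthogonal to Z lies in a fibre.

**Lemma 6.** *Let (X,B) be dlt, and let C be a non-invariant irreducible curve with C²=P·C=0. Then C is the support of a fibre of a fibration, and P is contained in fibres.*

*Proof.* The curve C meets no other component of P. Let p≥0 be its multiplicity in P. By Lemma 3(a), θ is everywhere transverse to C.

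Work in the family, near a very general time t₀. At a point near C, let τ be the value of t where its local θ-orbit meets C. This holomorphic function is canonical, so it descends from the charts and is defined in a neighbourhood of the compact curve C_{t₀}.

Since θt=f, the function t−τ is a unit times h^{p+1}, where h is a local equation of C. On the surface t=t₀, its level sets near zero are therefore disjoint compact curves. They are algebraic by Chow's theorem, so C_{t₀} is the support of a fibre and moves. Since t₀ is very general, C moves. ∎

### 5.2 Reduction to curves of canonical type

Take X from Proposition 4. By Lemma 5 we may assume that P≠0 and that P does not move.

A non-invariant component C of P would satisfy C²≥0 by Lemma 3(a), and C²≤0 by the index theorem. Then P would move by Lemma 6. So all components are invariant, and Lemma 3(b) gives

K_X·P = (K_X+B)·P ≤ P² = 0.

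Pass to the minimal resolution, and let Z be an integral multiple of the pull-back of P. Successively contract (−1)-curves orthogonal to Z. We obtain a smooth model S and a nef effective divisor Z≠0 that does not move. It satisfies Z²=0 and K_S·Z≤0, and D is regular on U=S∖Z.

Riemann–Roch forces K_S·Z=0. By the index theorem and adjunction, every curve C orthogonal to Z has K_S·C≥0. Hence K_S·C=0 for every component of Z. Also 𝒪(U)=k, since Z does not move.

The surface S is birationally ruled. Otherwise every (−1)-curve would lie in an effective pluricanonical divisor, and so would be orthogonal to Z. Then S would be minimal, with K_S nef and numerically proportional to Z. Log abundance for surfaces, applied to K_S+εZ, would make Z move.

### 5.3 Irrational ruled surfaces

Suppose S is ruled over a curve E of positive genus. Since K_S·Z=0, some component C of Z dominates E. We have 2p_a(C)−2=C²≤0. So C and E are smooth elliptic curves, C²=0, and C is a connected component of Z.

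Being irrational, C is not exceptional over X. It is thus an invariant polar component, of multiplicity p≥1. The restriction of θ trivializes T_C⊗𝒪(pC), so the normal bundle of C is torsion.

Suppose C′≠0 is an effective divisor of square zero disjoint from C. By the index theorem, aC−bC′ lies in Pic⁰(S)=Pic⁰(E) for some a,b>0. Its restriction to C is torsion, so it is itself torsion. Then C moves, which is excluded. Hence Z is supported on C.

The same argument on the étale cover S×_E C shows that C has degree one over E. Indeed, the preimage of C there consists of deg(C/E) disjoint sections.

A reducible fibre of the ruling would contain a (−1)-curve disjoint from the section C. So S is a ℙ¹-bundle. It has no section disjoint from C, so U is a nontrivial torsor under a line bundle of degree zero. That line bundle must be trivial, and U is the universal vector extension of E.

Analytically, U is the quotient of the (u,v)-plane by the lattice of pairs (period, quasi-period). Its function field is generated by ℘(u), ℘ᵤ(u) and ζ(u)−v. The Picard–Fuchs system descends to a regular algebraic lift of d/dt to U [BP, Appendix]. The derivation D differs from this lift by a regular vector field on the algebraic group U. That field is translation invariant, because 𝒪(U)=k. This is (E).

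### 5.4 Rational surfaces

Suppose S is rational. Then Z is connected, since two connected components would have linearly equivalent multiples. Let Y be the primitive integral divisor proportional to Z.

By Riemann–Roch there is G∈|K_S+Y|. Its components are orthogonal to Y, so G²=K_S·G≥0. By the index theorem G≡cY with c≥0. As Y does not move, G=cY and c is an integer. As K_S is not effective, c=0.

Thus Y∈|−K_S|, and Y has the configuration of a Kodaira fibre [Sa, STT]. Let ω be a 2-form with divisor −Y.

**Suppose that Y is reduced.** We show that D is regular on S and tangent to Y, so that Lemma 5 applies.

The singularities of Y have formal equations xy, y²−x³, y(y−x²) or xy(x−y). They are quasi-homogeneous, so the logarithmic de Rham complex computes H*_dR(U) [CNM]. Here and below we transfer algebraic statements from ℂ to k by a field isomorphism.

Consider the complexes 𝒞_S=[Ω¹(log Y)→Ω²(log Y)] and 𝒞_U=[Ω¹_U→Ω²_U], in degrees 1 and 2. Since H¹(𝒪_S)=H²(𝒪_S)=0, the composite

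ℍⁱ(𝒞_S) → ℍⁱ(𝒞_U) → Hⁱ_dR(U)

is bijective for i=1,2. For i=1 the second arrow is injective, because 𝒪(U)=k. So the first arrow is bijective for i=1 and injective for i=2.

Now compare, for the two complexes, the exact sequences

0 → ℍ¹ → H⁰(Ω¹) → H⁰(Ω²) → ℍ² → H¹(Ω¹) → H¹(Ω²).

Both groups H⁰(Ω²) equal kω. The last group vanishes on S, since Ω²(log Y)≅𝒪_S. Contraction with ω identifies vector fields with 1-forms. A diagram chase therefore gives

H⁰(S,T(−log Y)) = H⁰(U,T) and H¹(S,T(−log Y)) ↪ H¹(U,T). (3)

Regular lifts of d/dt tangent to Y exist locally on S, because the formal equations above have constant coefficients. They form a torsor under T(−log Y), and D trivializes this torsor on U. By the injection in (3) there is a global lift D₀. By the equality in (3), D−D₀ is regular on S and tangent to Y. The same is then true of D.

**Suppose that Y is not reduced.** Its type is one of D̃₄,…,D̃₈,Ẽ₆,Ẽ₇,Ẽ₈. We use the following known description [Ok, Sa, STT, OKSO].

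> For each type there is a family (S_{a,τ},Y_{a,τ}), defined over ℚ, with parameters a=(aᵢ) in an affine space and τ in an open subset of 𝔸¹, with these properties.
>
> 1. Every anticanonical pair of that type with h⁰(−K)=1 occurs in the family.
> 2. The periods of the normalized form ω on a suitable basis of H₂(U_{a,τ},ℂ) are 1 and the aᵢ.
> 3. The field ∂/∂τ has a regular lift to the family of open surfaces U_{a,τ}. This lift is the corresponding Painlevé equation, and its solutions continue in the family along every path in the τ-domain.
> 4. H⁰(U_{a,τ},T)=0 [STT, Proposition 2.1].

So S=S_{a,τ} with aᵢ,τ∈k. The Lie derivative of ω along D is hω, with h∈𝒪(U)=k. Transporting compact cycles by the flow shows that every period Π satisfies Π′=hΠ. The period 1 gives h=0. Hence all aᵢ are constant.

The pull-back of the Painlevé system by t↦τ(t) is now a second regular lift of d/dt to U. By property 4 it equals D. The function τ is not constant, since 𝒦 has no new constants. Thus 𝒦=k(w(τ),w′(τ)) for a solution w of a Painlevé equation.

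It remains to exclude the sixth equation. At our end, w is finitely branched around the limit of τ in ℙ¹. Every finitely branched local solution of the sixth equation is a convergent Puiseux–Laurent series. At a fixed singular point this is Iwasaki's theorem [Iw], and elsewhere it is the Painlevé property. So no element of 𝒦 would have an essential singularity, contrary to the choice of the end. Theorem A is proved. ∎

## 6. Proof of Theorem B

By [Go] we may assume that 𝒦=k(y,y′,y″) has transcendence degree 2. Fix an end. By the usual bounds for algebraic operations, it suffices to estimate the characteristics of a transcendence basis of 𝒦. After substituting t^N for t, we may take the relevant elements of 𝒦 to be single-valued for large |t|. The letter c denotes constants that may increase.

### 6.1 The cases of finite order

In cases (L) and (A), the solution is a curve in a fixed compact surface with derivative O(|t|ᶜ). So it has finite order.

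Consider case (P). Solutions of equations I, II and IV have finite order [Sh1, St2]. For III and V, the function w(eᶻ) is meromorphic in ℂ, with characteristic O(e^{cρ}) on |z|≤ρ [Sh2]. The map z=log τ(t) sends the slit annulus R≤|t|≤r, with bounded multiplicity, into a disc of radius O(log r). So w∘τ takes each value O(rᶜ) times there. It has finite order by the second main theorem.

In case (E), the Picard–Fuchs system is regular singular, so u and v grow polynomially in sectors. The entire function σ(u;g₂,g₃) satisfies log|σ|≤c(1+|u|²) when |g₂|=|g₃|=1, since these lattices form a compact family. By the maximum principle and homogeneity, log|σ| is bounded by a polynomial in |u|,|g₂|,|g₃|.

In each sector the generators of 𝒦 are therefore quotients of holomorphic functions bounded by exp|t|ᶜ. By Carleman's formula they take each value O(rᶜ) times in smaller sectors. Again they have finite order.

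### 6.2 Towers

Assume (T).

**Lemma 7.** *Every H∈𝓛 has finite order. Moreover, there is c such that, for large |t|:*

*(a) at each pole t₀ we have H=(t−t₀)^{−m}b(t) with m≤c, where b is holomorphic and |t₀|^{−c}≤|b|≤|t₀|ᶜ on the disc |t−t₀|≤|t₀|^{−c};*

*(b) outside these discs |H|≤exp|t|ᶜ, and the sum of their radii is finite.*

*Proof.* We may assume H∉k. The derivation D is regular on the curve of 𝓛, so DH is a global section of H*𝒪(2). Hence the spherical derivative of H is O(|t|ᶜ), and H has finite order.

A large pole t₀ is a time when the solution meets one of the finitely many poles p of H on that curve. By uniqueness of solutions, p is not invariant. So if m is its order, the m-th derivative of 1/H at t₀ is a value of the fixed nonzero algebraic function (Dᵐ(1/H))(p). Its modulus is at least |t₀|^{−c}, and the lower derivatives vanish.

The spherical bound gives |1/H|≤1 on a disc of radius |t₀|^{−c}. Cauchy's estimates now give (a). Statement (b) is the standard minimum modulus estimate for functions of finite order. ∎

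**The second step is Riccati.** After a constant Möbius transformation, x′=a₂x²+a₁x+a₀ with a₂≠0. The function w=−a₂x−(a₁+a₂′/a₂)/2 satisfies

w′+w²=q, with q∈𝓛.

Let A(r) be the normalized spherical area of w on R≤|t|≤r, and let n(r) count its poles there. Green's formula gives

$$A(r)=n(r)+\operatorname{Re}\frac1{2\pi i}\oint_{|t|=r}\frac{\bar w\,w'}{1+|w|^2}\,dt+O(1).$$

By the equation, the integrand equals −w+(w+q w̄)/(1+|w|²). Writing l(t₀) for the order of a pole t₀ of w, we obtain

$$A(r)=\sum_{t_0}\bigl(l(t_0)-\operatorname{Re}\operatorname{Res}_{t_0}w\bigr)+O\Bigl(r\max_{|t|=r}(1+|q|)\Bigr).\tag{4}$$

Where q is holomorphic, the poles of w are simple with residue 1. They contribute nothing to the sum.

There are O(rᶜ) poles of q. At each of them, Lemma 7(a) bounds the polar coefficients of q, and the inverse of its leading coefficient, by |t₀|ᶜ. There are two possibilities for a pole of w at such a point.

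- If l=1, the residue λ satisfies λ²−λ=q₋₂.
- If l≥2, then q has a pole of order 2l, and w₋ₗ²=q₋₂ₗ. The other polar coefficients of w follow in l−1 recursive steps, each dividing only by 2w₋ₗ.

In both cases l is bounded and the residue is O(|t₀|ᶜ). So the sum in (4) is O(rᶜ).

By Lemma 7(b), every sufficiently distant unit interval contains an r for which the last term of (4) is O(exp rᶜ). Since A is increasing, T(r,w)=O(exp rᶜ).

**The second step is Weierstrass.** The genus one curve has a finite étale map to its Jacobian, defined over 𝓛. Over 𝓛̄ it is multiplication by an integer followed by a translation. Since D commutes with translations by torsion points, it descends regularly to the Jacobian.

Let X,Y∈𝒦 be Weierstrass coordinates of the Jacobian over 𝓛. Its j-invariant is constant. So there is λ with λ¹²∈𝓛 such that X₀=X/λ² and Y₀=Y/λ³ satisfy the equation of a complex elliptic curve E₀. We have X₀′=hY₀ with h∈𝓛̄. Moreover

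h/λ = (X′−2Xλ′/λ)/Y ∈ 𝒦∩𝓛̄ = 𝓛.

Hence H=h¹² belongs to 𝓛.

Locally, (X₀,Y₀) is a holomorphic map from a finite branched cover of a disc to E₀, and h dt is the pull-back of the holomorphic differential. So |h|²=|H|^{1/6} is locally integrable. All poles of H therefore have order at most 11.

The function X₀⁶ lies in 𝒦 and is transcendental over 𝓛. Its spherical derivative is O(|h|), since E₀ is compact. By Lemma 7, the integral of |H|^{1/6} over R≤|t|≤r is O(rᶜ) on the discs and O(exp rᶜ) elsewhere. Thus T(r,X₀⁶)=O(exp rᶜ). This proves Theorem B. ∎

## 7. Proof of Theorem C

Let 𝒦=k(x,y) be the field of the given solution γ, and take X from Proposition 4. Resolve minimally the singular points of X outside P. This does not change P.

**Step 1: every pole C of x or y that is not contained in P is invariant.**

Suppose C is not invariant. We first note that γ avoids C∖P, except at finitely many times. Indeed, if γ met C∖P at t₀, solutions arbitrarily close to γ would pass through general points of C at t₀, and would have a pole there. This contradicts continuous dependence on initial conditions for the polynomial system.

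Blow up the points of C∖P with D𝔪⊂𝔪, and repeat. The derivation stays regular over them, and C² decreases. By Lemma 3(a) the process stops.

Let h and f be local equations of Cartier multiples of C and P. In characteristic zero, the minimal primes of a differential ideal are differential. So the functions Dʲh generate the unit ideal off P. On each affine chart we obtain

fᵉ/h ∈ Σ_{j≤n} 𝒪·Dʲh/h

for some e and n. By (1), m(rₙ,C)=O(m(rₙ,P))+o(T(rₙ)). At a large time when γ meets C it also meets P, and there ord h≤e·ord f+n. Hence N(r,C)=O(N(r,P)+log r). It follows that α·C=0.

Since P is numerically a multiple of α, we get P·C=0. The index theorem and Lemma 3(a) give C²=0. By Lemma 6, C is the support of a fibre, over a point p which is not invariant. It is disjoint from P.

For a local parameter z at p we have 1/z∈𝒪·Dz/z. So, at a suitable end, (1) shows that the solution on the base curve has negligible proximity to p. It therefore meets p infinitely often. Then γ meets C∖P infinitely often, a contradiction.

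**Step 2: continuation outside a finite set of times.**

We claim that there is a finite set Σ⊂ℂ with the following property. For a general initial time t_*, all solutions with initial value in some nonempty Zariski open set W⊂ℂ² continue holomorphically along every path in ℂ∖Σ.

If P=0, solutions continue in X by properness. If P≠0 does not move, they continue in the surface U of §§5.3–5.4. There the flow is affine-linear, or regular on S and tangent to Y, or a Painlevé flow. In all these cases Step 1 shows that the poles of x and y are invariant. They are never reached, which proves the claim.

Suppose P moves, so that it lies in fibres of a fibration. Solutions on the base continue along all paths outside a finite set of times. They lift to X, with x,y holomorphic, as long as they avoid the image of P. Invariant points of the base are never reached. It remains to cross a non-invariant point p under P. We use the following fact.

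> **(R)** Let φ(s,z) be holomorphic on the product of the universal cover of a punctured disc and a connected manifold Ω. If φ(·,z) is single-valued and holomorphic at 0 for z in a nonempty open set, then this holds for all z∈Ω.

To prove it, apply the identity theorem first to the monodromy and then to the Laurent coefficients.

In the family of base curves, p defines a connected curve transverse to the flow, once Σ is large enough. Around a point b of this curve take a small flow box, with s the time elapsed since crossing. The solutions over the box that avoid the poles of x and y are parametrized by a connected manifold, because the nearby fibres are smooth and irreducible.

Call b *good* if x and y are holomorphic at s=0 along all these solutions. By (R), goodness is locally constant in b. As in Step 1, the given solution crosses p infinitely often. At such a crossing it is holomorphic, and so are all nearby solutions. By (R) some b is good. Hence all are, and the claim follows.

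**Step 3: conclusion.**

Solutions close to γ are holomorphic on a disc containing Σ and t_*. By the argument for (R), all solutions starting in W are therefore entire.

The Taylor coefficients at t_* of a solution are polynomials in its initial value. Every point of ℂ² is the centre of a holomorphic disc whose boundary lies in W. By the maximum principle, the Cauchy estimates for these coefficients on the boundary also hold at the centre. So every solution is entire. ∎
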